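\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\title[Cauchy-Riemann cohomology of real orbits]{Cauchy-Riemann cohomology
of the orbits of real forms in complex flag manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\G}{\mathbf{G}}
\newcommand{\K}{\mathbf{K}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\I}{\mathbf{I}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ii}{\mathfrak{i}}
\newcommand{\cA}{\mathcal{A}}
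\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\db}{\bar\partial_M}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\begin{document}
\begin{abstract}
Let $M$ be any orbit of a real form $\G_0$ in a complex flag manifold.
We prove that the tangential Cauchy-Riemann operator of $M$ has closed
range, in all degrees, on rapidly decreasing forms and on tempered
currents with values in any homogeneous $CR$ bundle. The cohomology
groups are the smooth and the distribution globalizations of derived
functor modules. For the compact orbit they are completions of the
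algebraic cohomology of the Matsuki-dual open orbit. The main tool is
an a priori estimate valid for all representations of moderate growth.
\end{abstract}
\maketitle

\section*{Introduction}
A real form $\G_0$ of a complex semisimple Lie group $\G$ has finitely
many orbits in each flag manifold $X=\G/\Q$. J.~A.~Wolf \cite{Wolf}
began their study with the aim of realizing on them the representations
of $\G_0$, as the Borel-Weil-Bott theorem does for compact groups.
Every orbit $M$ is a homogeneous $CR$ manifold. Altomani, Medori and
Nacinovich \cite{AMN} analyzed its $CR$ structure, its equivariant
fibrations, and the compact submanifold $N$ in which it meets its
Matsuki dual $M^*$. The subject of this paper is the basic analytic
invariant of this structure, the cohomology of the tangential
Cauchy-Riemann operator $\db$ with values in a homogeneous bundle.

The central difficulty is to show that $\db$ has closed range, for
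otherwise the cohomology is not even a Hausdorff space. Homogeneity is
not enough: an invariant $CR$ structure on a $3$-torus can have small
divisors. For open orbits and forms of arbitrary growth the problem was
treated by Schmid \cite{Sch} and Wong \cite{Wong}. For general orbits
there is a theory with hyperfunction or real analytic coefficients, due
to Schmid and Wolf \cite{SW}, Hecht and Taylor \cite{HT}, and Kashiwara
and Schmid \cite{KS}. It yields the maximal and the minimal
globalizations of Harish-Chandra modules. It has been expected that
smooth and distribution coefficients, with growth conditions at the
boundary of $M$, yield the other two canonical globalizations (see
\cite{KS,KSa} for the sheaf-theoretic setting). We know of no proof of
this in the literature, even when $M$ is compact and the growth
conditions are void.

On a compact orbit, the subelliptic methods of $CR$ geometry apply in
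the degrees where the Levi form has enough nonzero eigenvalues (see
e.g.~\cite{HN}). This leaves out most degrees. For the isotropic
$k$-planes of $\mathbb{C}^{p,q}$, with $2\leq k<p\leq q$, the $CR$
dimension is $n=k(p+q-2k)$ and Kohn's condition $Y(j)$ fails whenever
$p-k\leq j\leq n-p+k$. Altomani \cite{Alt} proved that, for a
\emph{Levi-flat} compact orbit, the Dolbeault cohomology of $M^*$
injects densely into the $CR$ cohomology of $M$. Marini and Nacinovich
\cite{MN} compared the cohomologies of $N$ and $M^*$ in ranges of
degrees governed by pseudoconcavity.

We solve the problem for all orbits, all homogeneous $CR$ bundles and
all degrees (Theorem~\ref{thm:main}). The operator $\db$ has closed
range on rapidly decreasing forms and on tempered currents. The
tempered cohomology is the distribution globalization of a Zuckerman
derived functor module, and the rapidly decreasing cohomology is a
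Casselman-Wallach representation, in Serre duality with it. It follows
that an equation $\db u=f$ with tempered data has a tempered solution
as soon as it has any solution (Corollary~\ref{cor:solv}). On the
compact orbit the canonical solution loses at most a fixed number of
derivatives (Theorem~\ref{thm:loss}), and Altomani's theorem holds with
no assumption on the Levi form (Theorem~\ref{thm:dual}). We do not
compute the optimal loss, and we make no closed range assertion for
forms of unrestricted growth on noncompact orbits.

The Levi form plays no role in the proof. We show that \emph{every}
complex of smooth Fr\'echet representations of moderate growth has
closed range, provided that its cohomology has finite
$\K_0$-multiplicities and is annihilated by an ideal of finite
codimension in the center $Z(\fg)$ of the enveloping algebra
(Theorem~\ref{thm:crit} and Corollary~\ref{cor:crit}). The reason is
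that $Z(\fg)$ is elliptic away from the nilpotent cone, while a
frequency near this cone can be made smaller by the coadjoint action.
Closed range theorems for particular complexes of such representations
were recently obtained by Xiao and Yu \cite{XY}, for the homology of
nilradicals, and by Geng and Xue \cite{GX}, for theta lifts. Our
criterion does not rely on the Casselman-Wallach theorem
\cite{Cas,Wal}, and gives a short proof of it (Remark~\ref{rmk:cw}).

The paper is organized as follows. In \S\ref{sec:a} we define the
complexes and show that an ideal of finite codimension in $Z(\fg)$ acts
on them by maps homotopic to zero. In \S\ref{sec:b} we prove the a
priori estimate. For an admissible representation it is close to the
lower bounds for matrix coefficients of Bernstein and Kr\"otz
\cite{BK}; here it is essential that admissibility is not assumed. The
proof borrows the microlocal view of representations from
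\cite{Howe,NV}, and the use of a large Sobolev index against a growth
rate from the radial point estimates of \cite{Mel}. The closed range
criterion is derived in \S\ref{sec:c}.

In \S\ref{sec:d} we recall the gradient flow by which Mirkovi\'c, Uzawa
and Vilonen \cite{MUV} and Bremigan and Lorch \cite{BL} proved Matsuki
duality, and we estimate the time it needs to bring a point of $M$
close to $N$. In \S\ref{sec:e} we integrate along this flow to compute
the $\K_0$-finite cohomology by Taylor expansions along $N$, an idea
that goes back to \cite{Sch}. The main theorem is proved in
\S\ref{sec:f}, and \S\ref{sec:g} is devoted to the compact orbit.

\section{Tangential Cauchy-Riemann complexes}\label{sec:a}
Let $\G$ be a connected complex semisimple Lie group, $\G_0$ a
connected real form, and $\Q$ a parabolic subgroup. Let
$M=\G_0/\I_0$ be the orbit of the base point $x_0$ of $X=\G/\Q$. Lie
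algebras are denoted by German letters, and dropping the subscript $0$
means complexification. Thus $\ii=\fq\cap\bar\fq$ and
$T^{0,1}_{x_0}M=\fq/\ii$. We write $n=\dim\fq/\ii$, and $\fq^n$ for the
nilradical of $\fq$.

By \cite[Proposition 3.2]{AMN} we can fix a Cartan involution
$\vartheta$ and a $\vartheta$-stable Cartan subalgebra $\mathfrak{h}_0$
of $\fg_0$ contained in $\ii_0$. Let $\fg_0=\fk_0\oplus\fp_0$ be the
Cartan decomposition, $\K_0$ the corresponding maximal compact
subgroup, and
\[
\K_{00}=\K_0\cap\I_0,\qquad N=\K_0\cdot x_0 .
\]
The manifold $N$ is the base of the Mostow fibration of $M$
\cite[\S10]{AMN}. We give $\fg_0$ the Euclidean structure defined by
$\vartheta$ and let $\|g\|$ be the operator norm of $\Ad(g)$. Then
$\|g^{-1}\|=\|g\|\geq1$ and $\|gg'\|\leq\|g\|\,\|g'\|$.

In a finite dimensional representation $W$ of $\I_0$ the matrix
coefficients grow at most like a power of $\|h\|$. This follows from
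the Chevalley decomposition of $\I_0$: the Lie algebra of its unipotent
radical is the derived algebra of a solvable subalgebra
\cite[Propositions 3.2(4) and 3.4]{AMN}, and so acts nilpotently. A
section of the homogeneous bundle $\G_0\times_{\I_0}W$ is a function
$f:\G_0\to W$ with $f(gh)=h^{-1}f(g)$ for $h\in\I_0$. We write $gf$ and
$uf$ for the actions of $g\in\G_0$ and $u\in U(\fg)$ by left
translations, and $R_uf$ for the action by right translations. Set
\[
\|x\|=\min\{\|g\|\mid gx_0=x\},\qquad
\Sigma=\{g\in\G_0\mid \|g\|\leq2\|gx_0\|\}.
\]

\begin{dfn}
A smooth function $f$ on $\G_0$ is \emph{tempered} if each $uf$, for
$u\in U(\fg)$, grows at most like a power of $\|g\|$. A smooth section
$f$ is \emph{rapidly decreasing} if
$\sup_{g\in\Sigma}\|g\|^d|uf(g)|<\infty$ for all $d$ and $u$. A
differential operator between homogeneous bundles is \emph{tempered} if
it is a finite sum of terms $a\circ u$, with $u\in U(\fg)$ and $a$ a
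tempered bundle map.
\end{dfn}

These are the usual notions on the Nash manifold $M$ (see
\cite{AG,CS}). The rapidly decreasing sections form a
Fr\'echet-Schwartz space, which is a smooth representation of $\G_0$ of
moderate growth. Tempered differential operators act continuously on
these spaces and on their duals.

We shall use the following averaging. Convolve the characteristic
function of $\Sigma$ on the left with a bump function, obtaining
$\chi_1$. For a left Haar measure of $\I_0$, the function
$\int\chi_1(gh)\,dh$ is tempered and has a positive lower bound. Let
$\chi$ be the quotient of $\chi_1$ by it. If $a:\G_0\to W$ is tempered,
then
\begin{equation}\label{eq:av}
a^\natural(g)=\int_{\I_0}\chi(gh)\,h\cdot a(gh)\,dh
\end{equation}
is a tempered section, and $a^\natural=a$ if $a$ is a section. In
particular, exact sequences of homogeneous bundles have tempered
splittings.

\begin{dfn}
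A \emph{homogeneous $CR$ bundle} on $M$ is given by a finite
dimensional $(\fq,\I_0)$-module $E$. This is a representation of $\I_0$
together with an $\I_0$-equivariant representation $\rho$ of $\fq$ that
extends its differential.
\end{dfn}

The $E$-valued $(0,j)$-forms are the sections of the bundle with fiber
$\Lambda^j(\fq/\ii)^*\otimes E$, and $\db$ is the Chevalley-Eilenberg
differential for the action $Y\mapsto R_Y+\rho(Y)$ of $\fq$. Scalar
$(p,j)$-forms correspond to $E=\Lambda^p(\fg/\fq)^*$. Put
\[
E^\sharp=E^*\otimes\Lambda^{\mathrm{top}}(\fg/\fq)^*\otimes o,
\]
where $o$ is the orientation character of $\I_0$ on $\fg_0/\ii_0$. The
product of an $E$-valued $(0,j)$-form and an $E^\sharp$-valued
$(0,n-j)$-form is a density, and by Stokes' formula $\db$ is its own
transpose up to sign. We obtain five complexes:
\[
\cS(E)\subset\cT(E)\subset\cS'(E)\subset\cD'(E),\qquad
\cT(E)\subset\cE(E)\subset\cD'(E).
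\]
Here $\cS$, $\cT$, $\cE$ consist of the rapidly decreasing, the
tempered, and all the smooth forms, and $\cD'$ consists of all
currents. The complex $\cS'(E)$ of \emph{tempered currents} is the
strong dual of $\cS(E^\sharp)$. We denote the cohomology of $\cF(E)$ by
$H^j_{\cF}(M,E)$. It is the quotient by the range of $\db$, not by the
closure of the range.

\begin{lem}\label{lem:center}
There is an ideal $\cJ$ of finite codimension in $Z(\fg)$ such that
every $z\in\cJ$ acts on $E$-valued forms as $\db h+h\db$, for a
tempered differential operator $h$. In particular, $\cJ$ annihilates
the cohomology of each of the five complexes.
\end{lem}
\begin{proof}
On functions on $\G_0$, an element $z\in Z(\fg)$ acts as $R_{\check z}$,
where $\check z$ is its antipode. Let $\cJ$ consist of the $z$ for which
$\check z$ annihilates $U(\fg)\otimes_{U(\fq)}E^*$. This module has a
finite filtration with highest weight quotients, so $\cJ$ has finite
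codimension. For $z\in\cJ$ and $\lambda\in E^*$ we can write
\[
\check z\otimes\lambda={\sum}_i\big(u_iY_i\otimes\lambda_i
-u_i\otimes Y_i\lambda_i\big)\quad\text{in }U(\fg)\otimes E^*,
\qquad Y_i\in\fq .
\]
For a section $f$ of $E$ this gives
$\langle\lambda,zf\rangle=\sum_iR_{u_i}\langle\lambda_i,\db
f(Y_i)\rangle$. Express the right derivatives by left derivatives, and
average the coefficients by \eqref{eq:av}. We get a tempered $h_1$ with
$z=h_1\db$ in degree $0$.

Next we claim that a tempered operator $P$ on $(0,j)$-forms, with
$j\geq1$ and $P\db=0$, is of the form $h\db$ with $h$ tempered. If $P$
has order $m$, its principal symbol is a cycle of the Koszul complex
$S(\fg/\ii)\otimes\Lambda(\fq/\ii)$, with coefficients in a homogeneous
bundle. This complex is exact in exterior degree $j\geq1$. A tempered
splitting yields a tempered $h'$ of order $m-1$ such that $P-h'\db$ has
order less than $m$. The claim follows by induction on $m$.

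If $h_j$ has been found, then $(z-\db h_j)\db=0$. The claim gives
$h_{j+1}$ with $z=\db h_j+h_{j+1}\db$ in degree $j$.
\end{proof}

\section{An a priori estimate}\label{sec:b}
Let $V$ be a smooth Fr\'echet representation of $\G_0$. A continuous
seminorm $p$ on $V$ has \emph{growth $d$} if $p(gv)\leq\|g\|^dp(v)$ for
all $g$ and $v$. It then also has growth $d'$ for every $d'\geq d$. The
representation has \emph{moderate growth} if such seminorms define its
topology. This property passes to closed subrepresentations and to the
quotients by them.

The convolution algebra $\cA$ of compactly supported distributions on
$\G_0$ acts on $V$. It contains $\G_0$ and $U(\fg)$, and $Z(\fg)$ is
central in it. For a finite set $F$ of $\K_0$-types, let $e_F\in\cA$ be
the idempotent, supported on $\K_0$, that projects onto the
corresponding isotypic components. Let $\Delta=-\sum Y_i^2$, for an
orthonormal basis $(Y_i)$ of $\fg_0$.

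Fix an ideal $\cJ$ of finite codimension in $Z(\fg)$. Take generators
of $Z(\fg)$ whose symbols are the basic invariant polynomials. For each
generator choose a nonconstant polynomial in it that belongs to $\cJ$.
We get $z_1,\dots,z_r\in\cJ$ that generate an ideal of finite
codimension. The common zeros in $\fg_0^*$ of their principal symbols
$\sigma_1,\dots,\sigma_r$ are the nilpotent elements.

By theorems of Harish-Chandra, irreducible $(\fg,\K_0)$-modules are
admissible, and only finitely many have a given infinitesimal character
\cite[3.4.8 and 5.5.6]{Wal}. So there is a finite set $F_0$ that
contains a $\K_0$-type of every irreducible module annihilated by
$z_1,\dots,z_r$. We set $e=e_{F_0}$.

\begin{lem}\label{lem:ideal}
Every $e_F$ belongs to the two-sided ideal $\mathcal{I}$ of $\cA$
generated by $e,z_1,\dots,z_r$.
\end{lem}
\begin{proof}
Let $L\subset\cA$ be the $(\fg,\K_0)$-module generated by $e_F$ under
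left convolution. The finitely generated module $L/(L\cap\mathcal{I})$
is annihilated by $e$ and by the $z_k$. By the choice of $F_0$ it has
no irreducible quotient, and so it is zero.
\end{proof}

Let $B\subset\fg_0$ be a closed ball about $0$ such that $\exp$ is a
diffeomorphism near $2B$. For a compactly supported function $\phi$ on
$\fg_0$, let $[\phi]\in\cA$ be the direct image of $\phi\,dY$ by
$\exp$. Since $\det\Ad(g)=1$, we have
\begin{equation}\label{eq:conj}
g\,[\phi]\,g^{-1}=[\phi\circ\Ad(g)^{-1}].
\end{equation}
For an integer $s\geq1$, let $H^s_B$ be the space of functions
supported in $B$ with
\[
\|\phi\|_s^2=\|\phi\|_{L^2}^2+\|\nabla^s\phi\|_{L^2}^2
=\int(1+|\xi|^{2s})|\hat\phi(\xi)|^2d\xi<\infty .
\]
The point of the next lemma is that $a_\nu$, $b_\nu$ and $C_0$ do not
depend on $s$.

\begin{lem}[Lowering the frequency]\label{lem:dec}
There are finite families $(a_\nu)$, $(b_\nu)$ in $\G_0$ and a constant
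$C_0$ with the following property. For each $s\geq2$ there is a
constant $C_s$ such that, for every $\phi\in H^s_B$,
\begin{gather}
\label{eq:dec}
[\phi]={\sum}_\nu a_\nu[\phi_\nu]\,b_\nu+{\sum}_k\omega_kz_k,\\
\label{eq:decb}
\phi_\nu\in H^s_B,\qquad
\|\phi_\nu\|_s\leq C_02^{-s}\|\phi\|_s+C_s\|\phi\|_{s-1},
\end{gather}
where the $\omega_k$ are measures supported in $\exp(B)\exp(B)$, of
total mass at most $C_s\|\phi\|_s$.
\end{lem}
\begin{proof}
Choose a ball $U_0$ about $0$ with
$\exp(B)\exp(\bar U_0)\subset\exp(2B)$. For $x\in\exp B$ and $Y\in U_0$
put $\kappa_x(Y)=\log(x\exp Y)$. Let $\Lambda\geq1$ be a common bound
for the norms of the differentials $d\kappa_x$.

By the Jacobson-Morozov theorem, $0$ lies in the closure of every
nilpotent coadjoint orbit of $\G_0$. By compactness of the unit sphere
there are $g_1,\dots,g_l\in\G_0$ such that the open cones
\[
\Gamma_j=\{\xi\mid |g_j\cdot\xi|<|\xi|/(2\Lambda)\},\qquad
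\Gamma_k'=\{\xi\mid\sigma_k(\xi)\neq0\}
\]
cover $\fg_0^*\setminus\{0\}$. Take a smooth partition of unity
$1=\beta_0+\sum_{j\geq1}\beta_j+\sum_k\beta_k'$ on $\fg_0^*$. Here
$\beta_0$ has compact support, while $\beta_j$ and $\beta'_k$ vanish
near $0$, are homogeneous of degree $0$ for $|\xi|\geq1$, and are
supported in closed subcones of $\Gamma_j$ and $\Gamma'_k$.

For $\psi$ supported in $B$ we have $[\psi]z_k=[P_k\psi]$, where $P_k$
is a differential operator. Its principal symbol $p_k(Y,\xi)$ is a
nonzero multiple of $\sigma_k(\xi)$ at $Y=0$. Choose a smooth function
$0\leq\zeta\leq1$ on $\fg_0$, equal to $1$ on a ball $U\subset U_0$
about $0$. We take its support so small that it lies in $B$ and in all
the $\Ad(g_j)^{-1}B$, and that $p_k\neq0$ on
$\supp\zeta\times\supp\beta_k'$.

Cover $\exp B$ by finitely many sets $x_i\exp U$ with $x_i\in\exp B$. A
partition of unity gives
\[
[\phi]={\sum}_ix_i[\phi_i],\qquad
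\phi_i=\alpha_i\cdot(\phi\circ\kappa_{x_i}),\qquad
\alpha_i\in C_c^\infty(U).
\]
None of these choices depends on $s$. By the chain rule,
\begin{equation}\label{eq:chain}
\|\phi_i\|_s\leq C_0\Lambda^s\|\phi\|_s+C_s\|\phi\|_{s-1},\qquad
\|\phi_i\|_{s-1}\leq C_s\|\phi\|_{s-1},
\end{equation}
with $C_0=\max_i\sup|\alpha_i|\,|\det d\kappa_{x_i}|^{-1/2}$. Since
$\phi_i=\zeta\phi_i$, the function $\phi_i$ is the sum of
$\zeta\beta_0(D)\phi_i$, of the $\zeta\beta_j(D)\phi_i$, and of the
$\zeta\beta_k'(D)\phi_i$.

By \eqref{eq:conj}, we have
\[
[\zeta\beta_j(D)\phi_i]=g_j^{-1}[\phi_{ij}]\,g_j,\qquad
\phi_{ij}=(\zeta\beta_j(D)\phi_i)\circ\Ad(g_j)^{-1}\in H^s_B .
\]
The Fourier transform of $(\beta_j(D)\phi_i)\circ\Ad(g_j)^{-1}$ takes
the value $\beta_j(\xi)\hat\phi_i(\xi)$ at the point $g_j\cdot\xi$. By
the definition of $\Gamma_j$ and Leibniz' rule,
\[
\|\phi_{ij}\|_s\leq(2\Lambda)^{-s}\|\phi_i\|_s+C_s\|\phi_i\|_{s-1}.
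\]
Together with \eqref{eq:chain}, this is \eqref{eq:decb} for
$\phi_{ij}$.

Let $\psi_{ik}$ be the image of $\phi_i$ by the pseudodifferential
operator with left symbol $\zeta(Y)\beta'_k(\xi)/p_k(Y,\xi)$. It is
supported in $B$, and $\|\psi_{ik}\|_{L^2}\leq C_s\|\phi\|_s$. The
remainder
\[
\phi_{i0}=\zeta\beta_0(D)\phi_i+{\sum}_k
\big(\zeta\beta'_k(D)\phi_i-P_k\psi_{ik}\big)
\]
is supported in $B$ and is obtained from $\phi_i$ by an operator of
order $-1$. Hence $\|\phi_{i0}\|_s\leq C_s\|\phi\|_{s-1}$. With $g_0=1$,
we obtain \eqref{eq:dec} by taking $\nu=(i,j)$, $a_\nu=x_ig_j^{-1}$,
$b_\nu=g_j$ and $\omega_k=\sum_ix_i[\psi_{ik}]$.
\end{proof}

\begin{thm}[A priori estimate]\label{thm:est}
For every $d\geq0$ there are a constant $C$ and an integer $m$ with the
following property. Let $V$ be a smooth Fr\'echet representation and
$p$ a continuous seminorm of growth $d$ on $V$. Set
\[
p^\circ(v)=\sup_{g\in\G_0}\|g\|^{-d}p(egv)+{\sum}_kp(z_kv).
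\]
Then
\begin{equation}\label{eq:est}
p(v)\leq C\big(p^\circ(v)+p^\circ(\Delta^mv)\big)\qquad\forall v\in V.
\end{equation}
\end{thm}
\begin{proof}
Let $w=\sum_\nu\|a_\nu\|^d\|b_\nu\|^d$. Choose first $s$ and then
$\epsilon>0$ so that
\begin{equation}\label{eq:choice}
(2C_02^{-s}+C_s\epsilon)\,w\leq\tfrac14 .
\end{equation}
Define
\[
p_1(v)=\sup\{p([\phi]v)\mid\phi\in H^s_B,\ \|\phi\|_s\leq1\},\qquad
p_2(v)=\sup_g\|g\|^{-d}p_1(gv).
\]
Then $p_1\leq p_2\leq Cp$, so $p_2$ is finite. Both $p_2$ and $p^\circ$
have growth $d$. We shall prove that
\begin{equation}\label{eq:half}
p_1(v)\leq\tfrac12p_2(v)+Cp^\circ(v).
\end{equation}

By Rellich's lemma, the unit ball of $H^s_B$ has a finite subset $\Phi$
that is $\epsilon$-dense for $\|\cdot\|_{s-1}$. Write an element of the
ball as $\phi'+\phi''$, with $\phi'\in\Phi$, $\|\phi''\|_s\leq2$ and
$\|\phi''\|_{s-1}\leq\epsilon$. We apply Lemma~\ref{lem:dec} to
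$\phi''$. Since
$p(a_\nu[\phi_\nu]b_\nu v)\leq
\|a_\nu\|^d\|b_\nu\|^d\|\phi_\nu\|_s\,p_2(v)$, we get from
\eqref{eq:choice}
\[
p([\phi'']v)\leq\tfrac14p_2(v)+Cp^\circ(v).
\]

For $\phi'\in\Phi$ consider $\theta=[\phi']\,\eta\,e_F\,\eta$, where
$\eta$ is a smooth approximate identity supported in $\exp B$. By
choosing first $\eta$ and then $F$, we can make $[\phi']-\theta$
arbitrarily small in $H^s$, while its support stays in a fixed compact
set. A fixed partition of unity writes this difference as
$\sum y_i[\psi_i]$, with $y_i\in\G_0$ fixed and $\psi_i$ small in
$H^s_B$. So we can choose $\theta$, independently of $V$ and $p$, with
\[
p\big(([\phi']-\theta)v\big)\leq\tfrac14p_1(v).
\]
By Lemma~\ref{lem:ideal}, $\theta$ is a finite sum of terms
$\omega e\omega'$ and $\omega z_k$, where $\omega,\omega'$ are smooth
densities with compact support. Hence $p(\theta v)\leq Cp^\circ(v)$. As
$\Phi$ is finite, this proves \eqref{eq:half}.

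Apply \eqref{eq:half} to $gv$, divide by $\|g\|^d$ and take the
supremum over $g$. We get $p_2\leq\frac12p_2+Cp^\circ$, and therefore
$p_1\leq p_2\leq2Cp^\circ$.

Finally, right convolution by $\Delta^m$ is elliptic. For large $m$,
cutting off a local fundamental solution gives
$1=[\phi_1]\Delta^m+[\phi_2]$ in $\cA$, with $\phi_1,\phi_2\in H^s_B$.
Thus $p(v)\leq C(p_1(\Delta^mv)+p_1(v))$, and \eqref{eq:est} follows.
\end{proof}

\section{A criterion for closed range}\label{sec:c}
We write $e_\mu$ for the projector on a single $\K_0$-type $\mu$. In
the next proof it is important that the idempotent $e$ of
Theorem~\ref{thm:est} does not depend on $d$.

\begin{thm}[Closed range criterion]\label{thm:crit}
Let $T:V\to V'$ be a continuous $\G_0$-map between smooth Fr\'echet
representations of moderate growth. Assume that:
\begin{enumerate}
\item $\overline{TV}/TV$ is annihilated by an ideal $\cJ$ of finite
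codimension in $Z(\fg)$;
\item $T(e_\mu V)$ is closed for every $\K_0$-type $\mu$.
\end{enumerate}
Then $TV$ is closed.
\end{thm}
\begin{proof}
Replacing $V$ by $V/\ker T$ and $V'$ by $\overline{TV}$, we may assume
that $T$ is injective with dense range. Let $e$ and $z_1,\dots,z_r$ be
attached to $\cJ$ as in \S\ref{sec:b}. By (1) and (2), we have
$z_kV'\subset TV$ and $eV'\subset TV$. By the closed graph theorem,
$T^{-1}z_k$ and $T^{-1}e$ are continuous maps $V'\to V$.

Let $p$ be a continuous seminorm of some growth on $V$. There is a
continuous seminorm $p'$ of some growth on $V'$ such that
\[
p(ev)\leq p'(Tv),\qquad p(z_kv)\leq p'(Tv)\qquad\forall v\in V .
\]
Take $d$ so large that both $p$ and $p'$ have growth $d$. Then
$p^\circ(v)\leq(r+1)p'(Tv)$, and Theorem~\ref{thm:est} gives
\[
p(v)\leq C\big(p'(Tv)+p'(\Delta^mTv)\big).
\]
Thus $T$ is a topological embedding, and its range is closed.
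\end{proof}

A \emph{Casselman-Wallach representation} is a smooth Fr\'echet
representation of moderate growth that has finite
$\K_0$-multiplicities and is annihilated by an ideal of finite
codimension in $Z(\fg)$. Its $\K_0$-finite vectors form a
Harish-Chandra module, that is, a $(\fg,\K_0)$-module of finite length.

\begin{cor}\label{cor:crit}
Let $V^\bullet$ be a complex of smooth Fr\'echet representations of
moderate growth. Assume that $H^j(V^\bullet)$ is annihilated by an
ideal of finite codimension in $Z(\fg)$, and that
$\dim H^j(e_\mu V^\bullet)<\infty$ for every $\mu$. Then
$V^{j-1}\to V^j$ has closed range, and $H^j(V^\bullet)$ is a
Casselman-Wallach representation.
\end{cor}
\begin{proof}
A continuous map of Fr\'echet spaces whose range has finite codimension
has closed range. So condition (2) of Theorem~\ref{thm:crit} holds, and
(1) is clear.
\end{proof}

\begin{rmk}\label{rmk:cw}
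Let $V_1$, $V_2$ be Casselman-Wallach representations with the same
Harish-Chandra module $H$. Let $V$ be the closure of the diagonal copy
of $H$ in $V_1\oplus V_2$. The projections $V\to V_i$ are bijective on
$\K_0$-finite vectors, so they are injective with dense range. By
Theorem~\ref{thm:crit} they are isomorphisms. This is the uniqueness
theorem of Casselman and Wallach \cite{Cas,Wal,BK}. The representation
$V$ is the \emph{smooth globalization} $H^\infty$ of $H$. The
\emph{distribution globalization} $H^{-\infty}$ is the strong dual of
$(H^\vee)^\infty$, where $H^\vee$ is the contragredient module.
\end{rmk}

\section{The gradient flow}\label{sec:d}
Let $\mathbf{U}$ be the compact form of $\G$ with Lie algebra
$\fk_0\oplus i\fp_0$, and let $\fm=i\fk_0\oplus\fp_0$. The Killing form
is positive definite on $\fm$, and we extend it to a Hermitian product
on $\fg$. Choose $A\in\mathfrak{h}\cap\fm$ such that $\fq$ is the sum
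of the eigenspaces of $\ad A$ with nonnegative eigenvalues. Then
\[
Z:X\to\fm,\qquad Z(ux_0)=\Ad(u)A\quad(u\in\mathbf{U}),
\]
is an embedding. Since $\G=\mathbf{U}\Q$, we have
\begin{equation}\label{eq:xi}
\xi(g):=\Ad(g)^{-1}Z(gx_0)\in A+\fq^n\qquad\forall g\in\G .
\end{equation}
Write $Z=Z_{\fk}+Z_{\fp}$, with $Z_{\fk}\in i\fk_0$ and
$Z_{\fp}\in\fp_0$. Let $\Xi$ be the vector field on $X$ whose value at
$x$ is the tangent vector generated by $Z_{\fp}(x)\in\fg_0$. The flow
$x\mapsto x_t$ of $-\Xi$ commutes with $\K_0$. It preserves the
$\G_0$-orbits, because
\begin{equation}\label{eq:gamma}
x_t=\gamma_t(x)\,x,\qquad\text{where}\quad
\dot\gamma_t=-Z_{\fp}(x_t)\gamma_t,\quad\gamma_0=1 .
\end{equation}
The next lemma is due to \cite{MUV,BL}. We include a proof, since we
need the nondegeneracy of the Hessian.

\begin{lem}\label{lem:morse}
The function $\varphi=\frac12|Z_{\fp}|^2$ is a Morse-Bott function on
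$X$, and $\Xi$ is its gradient for a Riemannian metric. Each
$\G_0$-orbit contains exactly one critical manifold. The latter is a
$\K_0$-orbit, and the $\G_0$-orbit is its stable manifold for $-\Xi$.
The critical manifold in $M$ is $N$.
\end{lem}
\begin{proof}
We identify $X$ with its image in $\fm$. Let $Y\in\fm$, and let $Y_\pm$
be its components in the positive and negative eigenspaces of $\ad Z$.
Modulo the isotropy algebra of $Z$, the element $Y$ is equal to
$Y_--Y_+\in i\fm$. Hence it generates the tangent vector
$[Y_--Y_+,Z]=|\ad Z|\,Y$. Thus $\Xi=|\ad Z|\,Z_{\fp}$ is the gradient
of $\varphi$ for the metric
$\langle|\ad Z|^{-1}\,\cdot\,,\,\cdot\,\rangle$. The critical points
are those with $[Z_{\fk},Z_{\fp}]=0$. The point $x_0$ is one of them,
because $\mathfrak{h}$ is $\vartheta$-stable.

At a critical point let $\fg_{a,b}$ be the joint eigenspace where
$\ad Z_{\fk}=a$ and $\ad Z_{\fp}=b$. We have
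$\vartheta\fg_{a,b}=\fg_{a,-b}$, and the complexified tangent space is
$\bigoplus_{a+b\neq0}\fg_{a,b}$. For $Y\in i\fm$ and $\delta=[Y,Z]$,
the Hessian is
\[
|\delta_{\fp}|^2-\langle[Y,Z_{\fp}],\delta\rangle
=\tfrac12\langle(\varrho-\vartheta)\delta,\delta\rangle,\qquad
\text{where}\quad\varrho=\frac{a-b}{a+b}\ \text{ on }\fg_{a,b}.
\]
It vanishes on $\fg_{a,a}$, and it is $|\delta_{\fp}|^2$ on
$\fg_{a,0}$. On the remaining blocks $\fg_{a,b}\oplus\fg_{a,-b}$, its
value at $Y+\vartheta Y'$, with $Y,Y'\in\fg_{a,b}$, is
$|\varrho Y-Y'|^2/(2\varrho)$. In all cases the kernel is the part of
$[\fk,Z]$ in the block. So the critical set is a finite union of
nondegenerate $\K_0$-orbits.

The complexified tangent space of the $\G_0$-orbit is
$[\fk,Z]+|\ad Z|\,\fp$. It contains the blocks with $|a|\geq|b|$, where
the Hessian is nonnegative. It meets the other blocks, where the
Hessian is nonpositive, exactly in the kernel. Therefore a critical
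manifold $N'$ attracts a neighborhood of itself in its $\G_0$-orbit
$M'$, and its stable manifold has the dimension of $M'$. So the stable
manifold is an open subset of $M'$. Since the stable manifolds
partition $X$ and $M'$ is connected, the lemma follows.
\end{proof}

\begin{prop}\label{prop:time}
There are constants $c,C>0$ and a compact neighborhood $M_1$ of $N$ in
$M$ with the following property. If $g\in\G_0$, $x=gx_0$ and
$t\geq T(g):=C(1+\log\|g\|)$, then
\begin{equation}\label{eq:time}
x_t\in M_1\qquad\text{and}\qquad
\dist(x_t,N)\leq Ce^{-c(t-T(g))}.
\end{equation}
\end{prop}
\begin{proof}
By Lemma~\ref{lem:morse}, the trajectories in $M$ that start near $N$
converge to it exponentially and uniformly. It suffices to bound the
time needed to enter a given neighborhood of $N$. This is clear if $M$
is compact. Otherwise let $\partial M=\bar M\setminus M$, a compact
$\G_0$-invariant set. Normalize the metric so that $X$ has diameter at
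most $1$, and put $\ell(x)=1-\log\dist(x,\partial M)$. The flow at time
$t$ and its inverse have Lipschitz constants at most $e^{Ct}$, and the
action of $g^{-1}$ has Lipschitz constant at most $C\|g\|^C$. Hence
\begin{equation}\label{eq:ell}
\ell(x_t)\leq\ell(x)+Ct,\qquad\ell(gx_0)\leq C(1+\log\|g\|).
\end{equation}

Choose small neighborhoods $O''\Subset O'$ of each critical manifold
$N'\subset\partial M$. Since $N'$ is normally hyperbolic, the distance
of a trajectory from the local stable manifold of $N'$ grows
exponentially as long as the trajectory stays in $O'$ (see \cite{HPS}).
This stable manifold lies in $\partial M$. Call a \emph{visit} a time
interval that begins, at a time $t_0$, in $\bar O''$, and ends at the
first exit from $O'$. A visit of a trajectory in $M$ thus lasts at most
$C\ell(x_{t_0})$.

During each visit the trajectory crosses $O'\setminus O''$, and this
lowers $\varphi$ by a fixed amount. Outside the visits, until the
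neighborhood of $N$ is reached, $\varphi$ decreases at a fixed rate. So
the number of visits and the total time outside them are bounded
independently of $x$. By \eqref{eq:ell} and induction on the visits,
the total time is at most $C\ell(x)\leq C'(1+\log\|g\|)$.
\end{proof}

\section{The $\K_0$-finite cohomology}\label{sec:e}
Let $\mu$ be an irreducible representation of $\K_0$ on a space
$F_\mu$. For a complex $\cF$ of forms or currents we set
$\cF_\mu=\Hom_{\K_0}(F_\mu,\cF)$, so that
$e_\mu\cF=F_\mu\otimes\cF_\mu$. The elements of $\cF_\mu$ are the
$F_\mu^*$-valued forms with $f(kg)=\mu^*(k)f(g)$ for $k\in\K_0$. The
\emph{$\K_0$-finite part} of the cohomology is
$\bigoplus_\mu H^j(e_\mu\cF)$.

Let $\cT^\flat\subset\cT$ and $\cE^\flat\subset\cE$ be the subcomplexes
of the forms that vanish to infinite order along $N$. By Borel's lemma,
\[
\hat\cE=\cE/\cE^\flat=\cT/\cT^\flat
\]
is the complex of all formal Taylor series of forms along $N$.

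\begin{prop}\label{prop:flat}
The complexes $\cT^\flat_\mu(E)$ and $\cE^\flat_\mu(E)$ are exact, and
$\hat\cE_\mu(E)$ has finite dimensional cohomology.
\end{prop}
\begin{proof}
All three complexes are exact functors of $E$, by \eqref{eq:av}. Since
$\fq^n=[A,\fq^n]$ acts nilpotently on $E$, the long exact sequences
reduce us to the case $\rho(\fq^n)=0$.

The function $\xi$ of \eqref{eq:xi} satisfies
$\xi(kgh)=\Ad(h)^{-1}\xi(g)$ for $k\in\K_0$ and $h\in\I_0$. So the
interior product $\iota_\xi$ is a tempered $\K_0$-invariant bundle map.
We set
\[
D=\db\,\iota_\xi+\iota_\xi\,\db .
\]
This operator commutes with $\db$ and induces zero in cohomology. To
prove the first assertion, we show that it is bijective on
$\cT^\flat_\mu$ and on $\cE^\flat_\mu$.

For $x\in X$, let $\beta_x$ be the complex linear endomorphism of $\fg$
with $\beta_x(Y)=\frac{d}{dt}Z(\exp(tY)x)|_{t=0}$ for $Y\in\fg_0$. It
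is smooth on all of $X$. For $x=gx_0$, differentiating \eqref{eq:xi}
gives
\[
R_Y\xi+[Y,\xi]=\tilde\beta_gY,\qquad\text{where}\quad
\tilde\beta_g=\Ad(g)^{-1}\beta_x\Ad(g).
\]
In particular $\tilde\beta_g$ preserves $\fq$; it also vanishes on
$\ii$. Since $\rho(\xi)=\rho(A)$, Cartan's formula reads
\begin{equation}\label{eq:D}
\begin{aligned}
(Df)(Y_1,\dots,Y_j)={}&\big(R_\xi+\rho(A)\big)f(Y_1,\dots,Y_j)\\
&+{\sum}_if(Y_1,\dots,\tilde\beta_gY_i,\dots,Y_j).
\end{aligned}
\end{equation}
Here $R_\xi f(g)$ is the derivative of $f$ along the right invariant
complex vector field $Z(x)$. For $f\in\cE_\mu$, the derivative along
$Z_{\fk}(x)$ is $\mu^*(Z_{\fk}(x))f$. So on $\cE_\mu$ the operator $D$
is a transport operator along the \emph{real} vector field $\Xi$.

We integrate it. With the notation of \eqref{eq:gamma}, put
$g_t=\gamma_t(x)g$. Define $a_t(x)$ and $c_t(x)$ by $a_0=1$, $c_0=1$
and
\[
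\dot a_t=-a_t\,\mu^*(Z_{\fk}(x_t)),\qquad
\dot c_t=-\big(\ad Z_{\fp}(x_t)+\beta_{x_t}\big)c_t .
\]
Then $b_t=\Ad(g_t)^{-1}c_t\Ad(g)$ solves
$\dot b_t=-\tilde\beta_{g_t}b_t$. Hence it preserves $\fq$ and is the
identity on $\ii$. By \eqref{eq:D}, the operators
\[
(S_tf)(g)(Y_1,\dots,Y_j)=a_t\,e^{-t\rho(A)}f(g_t)(b_tY_1,\dots,b_tY_j)
\]
form a one-parameter group on $\cE_\mu$, with
$\frac{d}{dt}S_t=-S_tD=-DS_t$. They preserve $\cE^\flat_\mu$, because
the flow fixes $N$.

The maps $\gamma_t^{\pm1}$, $a_t$, $c_t$ solve linear equations whose
coefficients are smooth on the compact manifold $X$. By Gronwall's
lemma, these maps and each of their derivatives in $x$ grow at most
exponentially in $t$. Thus for each $u\in U(\fg)$ there are a constant
$C_u$ and finitely many $u'\in U(\fg)$ with
\begin{equation}\label{eq:St}
|u(S_tf)(g)|\leq C_u\,e^{C_ut}\|g\|^{C_u}{\sum}_{u'}|u'f(g_t)|
\qquad(t\geq0).
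\end{equation}
Also $\|g_t\|\leq e^{Ct}\|g\|$. Let $f\in\cE^\flat_\mu$. For
$x_t\in M_1$ and every $k$ we have
\[
|u'f(g_t)|\leq C_{f,u',k}\,\|g_t\|^{d}\dist(x_t,N)^k .
\]
The exponent $d$ depends only on the growth of the fiber as an
$\I_0$-module, and not on $k$. Taking $k$ large and using
\eqref{eq:time}, we obtain
\begin{equation}\label{eq:tail}
|u(S_tf)(g)|\leq C\|g\|^{C}e^{-(t-T(g))}\qquad\text{for }t\geq T(g),
\end{equation}
with $C$ depending on $f$ and $u$. Therefore $S_tf\to0$, and
$Gf=\int_0^\infty S_tf\,dt$ converges, locally uniformly with all
derivatives. So $Gf\in\cE^\flat_\mu$, and $DG=GD=1$.

If $f$ is also tempered, then \eqref{eq:St} bounds $u(S_tf)(g)$ by
$C\|g\|^C$ for $0\leq t\leq T(g)$, because $T(g)$ is logarithmic in
$\|g\|$. Together with \eqref{eq:tail}, this shows that $Gf$ is
tempered. The first assertion is proved.

Now filter $\hat\cE^j_\mu$ by the order of vanishing along $N$. The
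graded pieces are the finite dimensional spaces
\[
\big(S^k(\fg/(\fk+\ii))^*\otimes\Lambda^j(\fq/\ii)^*\otimes E\otimes
F_\mu^*\big)^{\K_{00}} .
\]
Since $\Xi$ vanishes on $N$, the operator $D$ preserves the filtration.
On the $k$-th piece it is the sum of two commuting operators. One is
induced on $S^k$ by the linearization of $\Xi$, and the other acts on
the remaining factors and does not depend on $k$. By
Lemma~\ref{lem:morse}, the eigenvalues of the first are at least $ck$,
with $c>0$. So $D$ is bijective on the series of sufficiently high
order, which form a subspace of finite codimension. It follows that
$\hat\cE_\mu=\ker D^l\oplus\operatorname{im}D^l$ for large $l$. The
first subcomplex is finite dimensional. The second is exact, because
$D$ is bijective on it.
\end{proof}

Let $I_{\fq}$ be the right adjoint of the restriction functor from
$(\fg,\K_0)$-modules to $(\fq,\K_{00})$-modules. Its right derived
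functors give the \emph{Zuckerman modules}
\[
\cR^j(E)=(R^jI_{\fq})(E),
\]
taken here without any shift of the parameter (see
\cite[Chapter II]{KV}).

\begin{lem}\label{lem:formal}
The $\K_0$-finite part of $H^j(\hat\cE(E))$ is isomorphic to $\cR^j(E)$
as a $(\fg,\K_0)$-module.
\end{lem}
\begin{proof}
For an $(\ii,\K_{00})$-module $W$, let $J(W)$ be the $\K_{00}$-finite
part of $\Hom_{U(\ii)}(U(\fq),W)$. The functor $J$ is exact, and it is
right adjoint to restriction. Let
$P_\mu=U(\fg)\otimes_{U(\fk)}F_\mu$, which is a projective
$(\fg,\K_0)$-module. By the Poincar\'e-Birkhoff-Witt theorem,
\begin{equation}\label{eq:pbw}
P_\mu\simeq U(\ii)\otimes_{U(\ii\cap\fk)}
\big(S(\fg/(\fk+\ii))\otimes F_\mu\big)
\end{equation}
as an $(\ii,\K_{00})$-module. Since $\ii\cap\fk$ is the complexified
Lie algebra of $\K_{00}$, this module is projective too. Hence
\[
\Hom_{\K_0}\big(F_\mu,R^bI_{\fq}(J(W))\big)
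=\Ext^b_{\ii,\K_{00}}(P_\mu,W)=0\qquad\text{for }b>0 .
\]
So $\cR^j(E)$ can be computed by applying $I_{\fq}$ to the Koszul
resolution $E\to J(\Lambda^\bullet(\fq/\ii)^*\otimes E)$.

If $W$ is a finite dimensional $\I_0$-module, evaluation at $1$ defines
by adjunction a $(\fg,\K_0)$-map from the $\K_0$-finite formal sections
along $N$ to $I_{\fq}(J(W))$. It is bijective: by \eqref{eq:pbw}, on
both sides the multiplicity space of $\mu$ is complete for a filtration
with graded pieces
$\Hom_{\K_{00}}(S^k(\fg/(\fk+\ii))\otimes F_\mu,W)$. Under this
isomorphism $\db$ becomes the Koszul differential, both being given by
the Chevalley-Eilenberg formula.
\end{proof}

\begin{prop}\label{prop:kfin}
The module $\cR^j(E)$ has finite $\K_0$-multiplicities. The inclusions
among $\cT$, $\cS'$, $\cE$, $\cD'$ induce isomorphisms of the
$\K_0$-finite parts of their $j$-th cohomology groups, and Taylor
expansion along $N$ identifies these with $\cR^j(E)$.
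\end{prop}
\begin{proof}
By Proposition~\ref{prop:flat} and Lemma~\ref{lem:formal}, it only
remains to treat the inclusions $\cT\subset\cS'$ and $\cE\subset\cD'$.
Let $\Omega$ be the Casimir element. The ideal of
Lemma~\ref{lem:center} contains $P(\Omega)$ for some nonconstant
polynomial $P$. There is a constant $c$ such that
$P(\Omega)e_\mu=P(c-\Delta)e_\mu$ in $\cA$. As $P(c-\Delta)$ is
elliptic, we have $1=\eta+\alpha P(c-\Delta)$, with $\alpha\in\cA$ and
$\eta$ smooth with compact support. Therefore
\[
e_\mu=e_\mu\eta e_\mu+e_\mu\alpha e_\mu P(\Omega).
\]
By Lemma~\ref{lem:center}, $e_\mu\eta e_\mu$ induces the identity on
$H^j(e_\mu\cF)$ for each of the four complexes. Being a smooth density
with compact support, it maps $\cS'$ into $\cT$ and $\cD'$ into $\cE$.
It thus inverts both inclusions in cohomology.
\end{proof}

\section{The cohomology of a general orbit}\label{sec:f}
We can now prove the main result.

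\begin{thm}[Cohomology of the orbits]\label{thm:main}
Let $M$ be any $\G_0$-orbit in a complex flag manifold, $n$ its $CR$
dimension, and $E$ a homogeneous $CR$ bundle on $M$. Then, in every
degree $j$:
\begin{enumerate}
\item $\db$ has closed range on the rapidly decreasing forms $\cS(E)$
and on the tempered currents $\cS'(E)$;
\item $H^j_{\cS}(M,E)$ is a Casselman-Wallach representation, and its
strong dual is $H^{n-j}_{\cS'}(M,E^\sharp)$;
\item there are topological isomorphisms of $\G_0$-modules
\[
H^j_{\cS'}(M,E)\simeq\cR^j(E)^{-\infty},\qquad
H^j_{\cS}(M,E)\simeq\big(\cR^{n-j}(E^\sharp)^\vee\big)^{\infty}.
\]
\end{enumerate}
\end{thm}
\begin{proof}
We use the standard duality for a complex of Fr\'echet-Schwartz spaces
and its strong dual (cf.~\cite{Se}). If one of the two complexes has
finite dimensional cohomology, then it has closed ranges. If one has
closed ranges, then so has the other, and their cohomology groups are
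strong duals of each other.

The dual of $e_\mu\cS(E)$ is $e_{\mu^*}\cS'(E^\sharp)$, which has
finite dimensional cohomology by Proposition~\ref{prop:kfin}. Hence
$e_\mu\cS(E)$ has finite dimensional cohomology. By
Lemma~\ref{lem:center}, Corollary~\ref{cor:crit} applies to $\cS(E)$.
So this complex has closed ranges, and its cohomology groups are
Casselman-Wallach representations. Since $(E^\sharp)^\sharp=E$, duality
gives (1) and (2).

By (2) and Proposition~\ref{prop:kfin}, the Harish-Chandra module of
$H^j_{\cS}(M,E)$ is contragredient to $\cR^{n-j}(E^\sharp)$. Now (3)
follows from Remark~\ref{rmk:cw}.
\end{proof}

\begin{cor}[Solutions with polynomial growth]\label{cor:solv}
Let $f$ be a tempered $E$-valued current on $M$. If $f=\db u$ for some
current $u$, then $f=\db u'$ for some tempered current $u'$.
\end{cor}
\begin{proof}
By Proposition~\ref{prop:kfin}, all the isotypic components of the
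class of $f$ in $H^j_{\cS'}(M,E)$ vanish. By Theorem~\ref{thm:main},
this class is a continuous functional on $H^{n-j}_{\cS}(M,E^\sharp)$.
It vanishes on the $\K_0$-finite vectors, which are dense, and so it is
zero.
\end{proof}

\begin{rmk}
Let $M$ be open, and let $E$ come from a homogeneous holomorphic bundle
on $X$. Then the tempered currents are those that extend to $X$. So on
every flag domain an extendible $\bar\partial$-exact current has an
extendible primitive. For the line bundles used in \cite{Sch} to
realize the discrete series, Theorem~\ref{thm:main} identifies the
extendible cohomology with the space of distribution vectors of the
unitary representation.
\end{rmk}

\section{The closed orbit}\label{sec:g}
Let $M$ be the closed orbit. The maximum of $\varphi$ on $M$ is attained
at a fixed point of the flow, hence on $N$. So $\varphi$ is constant on
$M$ and $M=N$. The growth conditions are void:
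$\cS=\cT=\cE$ and $\cS'=\cD'$. We write $H^j(M,E)$ for the usual smooth
$CR$ cohomology. By Theorem~\ref{thm:main} and
Proposition~\ref{prop:kfin},
\begin{equation}\label{eq:closed}
H^j(M,E)\simeq\cR^j(E)^\infty .
\end{equation}

Fix $\K_0$-invariant metrics on $M$ and on the bundles. Let
$\langle\mu\rangle^2-1$ be the eigenvalue of the Laplacian of $\K_0$ on
the type $\mu$. Since $\K_0$ is transitive on $M$, the isotypic
components of $\cE(E)$ are finite dimensional, and the Sobolev norms
are given by
$\|f\|_{(s)}^2=\sum_\mu\langle\mu\rangle^{2s}\|e_\mu f\|_{L^2}^2$.

\begin{thm}[Finite loss of derivatives]\label{thm:loss}
Let $M$ be the closed orbit and $E$ a homogeneous $CR$ bundle. There
are constants $C$ and $m$ such that
\begin{equation}\label{eq:loss}
\|u\|_{(s)}\leq C\,\|\db u\|_{(s+m)}\qquad\forall s\in\mathbb{R},
\end{equation}
for every smooth $E$-valued form $u$, of any degree, that is orthogonal
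to $\ker\db$. In particular, a smooth form that is exact as a current
has a smooth primitive, which can be taken real analytic if the form is
real analytic.
\end{thm}
\begin{proof}
By Theorem~\ref{thm:main} and the open mapping theorem, $\db$ is a
topological isomorphism of $\cE^j/\ker\db$ onto its range. Applied to
the quotient of the $L^2$ norm, this gives \eqref{eq:loss} for $s=0$.
Each $e_\mu u$ is again orthogonal to the kernel. Hence
\begin{equation}\label{eq:div}
\|e_\mu u\|_{L^2}\leq C\langle\mu\rangle^m\|e_\mu\db u\|_{L^2},
\end{equation}
and \eqref{eq:loss} follows for all $s$. If $f$ is exact as a current,
then each $e_\mu f$ is exact, and we add up their primitives of least
norm. By \eqref{eq:div}, rapid or exponential decay of the components
is preserved. These conditions characterize smoothness and real
analyticity.
\end{proof}

Let $\K\subset\G$ be the complexification of $\K_0$. Since
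$\fg=\fk+\ii$, the orbit $M^*=\K\cdot x_0$ is Zariski open in $X$. It
is the Matsuki dual of $M$ \cite{Mat}. Assume now that $E$ is a
rational $\Q$-module, and let $\mathbb{E}=\G\times_{\Q}E$. We denote by
$H^j_{\mathrm{alg}}(M^*,\mathbb{E})$ the cohomology of its sheaf of
algebraic sections, and by $H^j(M^*,\mathbb{E})$ its Dolbeault
cohomology.

\begin{thm}[Comparison with the Matsuki dual]\label{thm:dual}
For every $j$, the spaces $H^j(M^*,\mathbb{E})$ and $H^j(M,E)$ are
Hausdorff. The natural maps
\begin{equation}\label{eq:res}
H^j_{\mathrm{alg}}(M^*,\mathbb{E})\longrightarrow H^j(M^*,\mathbb{E})
\longrightarrow H^j(M,E)
\end{equation}
are injective with dense range, and they identify the first space with
the $\K_0$-finite part of the other two. Hence
\[
H^j(M,E)\simeq H^j_{\mathrm{alg}}(M^*,\mathbb{E})^\infty .
\]
\end{thm}
\begin{proof}
Let $\mathbf{S}=\K\cap\Q$, with Lie algebra $\fs$. Let $\Q^r$ be the
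centralizer of $A$, which is a Levi factor of $\Q$. The group
$\Q\cap\vartheta\Q$ has the $\vartheta$-stable Levi factor
$\Q^r\cap\vartheta\Q^r$. Taking fixed points of $\vartheta$, we see
that $\mathbf{S}$ is the semidirect product of
$\mathbf{L}=\K\cap\Q^r$ and a unipotent group. The group $\mathbf{L}$
is stable under the conjugation of $\G$ with respect to $\mathbf{U}$,
so it is the complexification of $\K_{00}$. Thus $Y=\K/\mathbf{L}$ is
an affine variety, and $\pi:Y\to M^*$ is a fiber bundle whose fibers
are affine spaces.

The relative de Rham complex of $\pi$, with coefficients in
$\pi^*\mathbb{E}$, therefore computes the cohomology of $\mathbb{E}$ on
$M^*$, both algebraically and analytically. Its global sections are the
first two of the relative Lie algebra complexes
\begin{equation}\label{eq:three}
C^\bullet(\fs,\K_{00};\mathcal{B}\otimes E),\qquad
\mathcal{B}=\mathbb{C}[\K]\subset\mathcal{O}(\K)\subset C^\infty(\K_0).
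\end{equation}
The third one is $\cE(E)$, because $\fq=\fs+\ii$.

The inclusions in \eqref{eq:three} induce the maps \eqref{eq:res}.
Indeed, consider the smooth complex of the involutive bundle
$(d\pi)^{-1}(T^{0,1}M^*)$ on $Y$. It is a fine resolution of
$\pi^{-1}\mathcal{O}(\mathbb{E})$. It receives continuous
quasi-isomorphisms from the Dolbeault complex of $M^*$ and from the
holomorphic relative de Rham complex. Restriction to
$\K_0/\K_{00}\subset Y$ maps it to $\cE(E)$, compatibly with both. A
continuous quasi-isomorphism of Fr\'echet complexes induces topological
isomorphisms in cohomology, so the topologies agree as well.

The first complex in \eqref{eq:three} is the $\K_0$-finite part of the
other two. A smooth function $f$ on $\K_0$ extends holomorphically to
$\K$ if and only if $\|e_\mu f\|_{L^2}=O(e^{-r\langle\mu\rangle})$ for
every $r>0$. By \eqref{eq:div}, an element of the second or of the
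third complex is therefore exact in that complex if and only if all its
isotypic components are exact. So both complexes have closed ranges,
and the maps \eqref{eq:res} are injective. Their ranges are dense,
because $\K_0$-finite vectors are dense. The maps are
$\fg$-equivariant, and the last assertion follows from
Theorem~\ref{thm:main}.
\end{proof}

\begin{cor}
The group $H^j(M,E)$ is finite dimensional if and only if
$H^j_{\mathrm{alg}}(M^*,\mathbb{E})$ is, and then the maps
\eqref{eq:res} are isomorphisms. If $X\setminus M^*$ has codimension
$c$, then restriction gives isomorphisms
\[
H^j(X,\mathbb{E})\simeq H^j(M,E)\qquad\text{for }j\leq c-2 .
\]
\end{cor}
\begin{proof}
A Hausdorff space with a dense finite dimensional subspace is equal to
that subspace. For $j\leq c-2$ the restriction
$H^j(X,\mathbb{E})\to H^j_{\mathrm{alg}}(M^*,\mathbb{E})$ is bijective,
since the local cohomology of $\mathbb{E}$ along $X\setminus M^*$
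vanishes in degrees less than $c$.
\end{proof}

\end{document}
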